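\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,float}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypo}{Hypothesis}
\newtheorem{notation}{Notation}
\newtheorem*{rem}{Remark}

\def\eps{\varepsilon}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\DD{{\mathbb D}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\dd{{\rm d}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\paragraph{\it #1}~\\}

\title{Non-quantized energy pumping in a two-level system: the case of three
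incommensurate frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A two-level quantum system driven at several incommensurate frequencies can
transfer energy from one drive to another. The long-time rate of this transfer
is given by the degree, in the sense of Fr\k{a}czek, of a quasiperiodic cocycle
in $SU(2)$. With two driving frequencies this degree is known to be an integer.
With more frequencies it is given by Chern numbers as soon as there is a smooth
invariant line bundle.

We prove that quantization fails with three frequencies. For almost every
rotation of the two-torus, every non-negative number is the degree of a real
analytic cocycle. Accordingly, for almost every triple of frequencies, a real
analytic drive can pump energy at any prescribed rate.

The proof lowers the degree by a small prescribed fraction through an
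arbitrarily small analytic perturbation. This perturbation is an exact
reflectionless lattice of solitons. A small divisor estimate controls the
interaction of almost coinciding poles, and a trace formula gives the smallness.
\end{abstract}

\section{Introduction}

Martin, Refael and Halperin \cite{MRH} observed that a spin driven slowly at two
incommensurate frequencies pumps energy between the drives, at a rate fixed by a
Chern number. For two frequencies, the quantization of the long-time rate needs
no adiabatic assumption: it follows from a theorem on cocycles over circle
rotations \cite{Fr2}. In this article we ask whether this remains true with more
frequencies, and we answer in the negative. The examples are analytic, and they
exist for a full measure set of Diophantine frequencies.

\subsection{Driven two-level systems}

Let $\T=\R/\Z$, let $\omega\in\R^r$ have rationally independent entries, and let
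$H$ be a smooth function on $\T^r$ with values in the traceless Hermitian
$2\times2$ matrices. The propagator solves
\[
i\partial_tU(t,\vartheta)=H(\vartheta+t\omega)U(t,\vartheta),\qquad
U(0,\vartheta)=I.
\]
The work done by the $j$-th drive up to time $t$ is the observable
\[
\omega_j\int_0^tU(t',\vartheta)^{-1}\partial_jH(\vartheta+t'\omega)
U(t',\vartheta)\,dt'=i\omega_jU(t,\vartheta)^{-1}\partial_jU(t,\vartheta).
\]
Divided by $t$, it converges in $L^2(\T^r)$ by the mean ergodic theorem. By
ergodicity, the eigenvalues $\pm\cP_j(H)$ of the limit are almost everywhere
constant. We call
\[
\cP_j(H)=|\omega_j|\lim_{t\to\infty}\frac1t\|\partial_jU(t,\cdot)\|_{L^2}
\]
the \emph{pumping rate}. Matrices carry the operator norm.

\subsection{The degree of a cocycle}

The return map to the section $\vartheta_r=0$ is a cocycle
$A:\T^{r-1}\to SU(2)$ over a rotation $T\theta=\theta+a$. Its iterates are
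$A^{(n)}(\theta)=A(T^{n-1}\theta)\cdots A(\theta)$. Its \emph{degree} in the
direction $v$ is
\begin{equation}
\label{deg}
\deg_vA:=\lim_{n\to\infty}\frac{\|\partial_vA^{(n)}\|_{L^2}}{2\pi n}
=\inf_{n\geq1}\frac{\|\partial_vA^{(n)}\|_{L^2}}{2\pi n},
\end{equation}
the two expressions being equal by subadditivity. In particular $\deg_v$ is
upper semicontinuous in the $C^1$ topology.

Up to the factor $2\pi$, this notion is due to Fr\k{a}czek \cite{Fr1}, who
raised the question of its possible values. Over the circle, he proved that the
degree of a $C^2$ cocycle is an integer, first for the golden mean \cite{Fr1}
and then for all irrational rotations \cite{Fr2}. The same quantization is
central in Krikorian's global density theorem \cite{Kr} and in its extension to
compact semisimple groups by Karaliolios \cite{Ka}. For the analytic theory we
refer to \cite{HPZ}. All these works use renormalization over the circle.

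The degree over $\T^2$ is also introduced in \cite{Fr1}. For
$a=(\alpha,\beta)$, the two partial degrees found there are either integers, or
$|\beta|$ and $|\alpha|$. More generally, if $A$ has a smooth invariant line
bundle, there are three Chern numbers $c_1,c_2,c_3\in\Z$ such that
\begin{equation}
\label{quant}
\deg_vA=|(c_2+\beta c_3)v_1-(c_1+\alpha c_3)v_2|
\end{equation}
(see Lemma~\ref{Lm_class}). To our knowledge, it was not known whether any other
value occurs. Spectral consequences of a non-zero degree over general bases are
studied in \cite{Ti}, and Chern classes of invariant lines over $\T^2$ in
\cite{Az}.

In the physics literature, two-frequency drives are classified by Chern numbers
in \cite{CMC1}, and quantized responses of three-frequency drives are described
in \cite{LCC}. Departures from integer quantization have been reported for
commensurate frequencies \cite{PR}, and over finite times at a topological
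transition \cite{CMC2}. Here the frequencies are incommensurate and the time is
infinite.

\subsection{Main results}

\subsubsection{The values of the degree}

We set $e(x)=\exp(2\pi ix)$ and
\[
E(x)=\diag(e(-x),e(x)).
\]
An integer vector is \emph{primitive} if its entries have greatest common
divisor $1$.

\begin{theorem}
\label{Th_deg}
There exist a set $\cG\subset\R^2$ of full measure and an absolute constant
$h>0$ with the following property. Let $(\alpha,\beta)\in\cG$, let $v\in\R^2$ be
a unit vector, let $q\in\Z^2$ be primitive, and let $0<d<|q\cdot v|$. Then for
all $\eps>0$ there is a cocycle $A:\T^2\to SU(2)$ over the rotation by
$(\alpha,\beta)$, holomorphic for $|\im\theta|<hd/8$, such that
\[
\deg_vA=d\qquad\textrm{and}\qquad
\sup_{|\im\theta|<hd/8}\|A(\theta)-E(q\cdot\theta)\|\leq\eps.
\]
\end{theorem}

The number $|q\cdot v|$ can be arbitrarily large, and constant cocycles have
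degree zero. Hence every $d\geq0$ is attained, whereas Eq.~\eqref{quant} allows
only countably many values. When $d>0$, the eigenspaces of the $L^2$ limit of
$n^{-1}(A^{(n)})^{-1}\partial_vA^{(n)}$ are measurable invariant lines. We
therefore obtain the following.

\begin{corollary}
Over almost every rotation of $\T^2$, there are real analytic cocycles in
$SU(2)$ of non-zero degree which have a measurable invariant line field but no
smooth one.
\end{corollary}

\subsubsection{The values of the pumping rate}

\begin{theorem}
\label{Th_pump}
For almost every $\omega\in\R^3$ and for every $\cP\geq0$, there is a real
analytic traceless Hermitian $H$ on $\T^3$ such that $\cP_1(H)=\cP$.
\end{theorem}

The same holds for $r>3$, by taking $H$ independent of the additional phases.
Table~\ref{table1} sums up the situation.

\begin{table}[H]
\begin{center}
\begin{tabular}{l|c}
analytic drives & values of $\cP_1/(2\pi|\omega_1|)$\\
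\hline\hline
$r=2$ \cite{Fr2} & contained in $\Z\omega_2$\\
\hline
$r=3$, with a smooth invariant line & contained in $\Z\omega_2+\Z\omega_3$\\
\hline
$r\geq3$, almost every $\omega$ & all of $[0,\infty)$
\end{tabular}
\end{center}
\caption{\label{table1}Possible pumping rates.}
\end{table}

The Hamiltonian in Theorem~\ref{Th_pump} depends on $\omega$, and we make no
claim about typical drives. We prescribe the rate of one drive, and leave open
whether all the rates can be prescribed together.

\subsubsection{The mechanism}

The diagonal entries of $E(x)$ wind once. Inserting a soliton at some time
multiplies them by a Blaschke factor and its inverse, which removes one turn.
Over a circle rotation, invariance forces the number of solitons inserted per
unit time to be an integer. On $\T^2$, the second variable can select the
insertion times, and their density may be a small number $\sigma=N\beta-n$. We
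place the poles at a distance of order $1/N$ from the real axis. As
$N\to\infty$, the perturbation then tends to zero while the loss of degree stays
close to $\sigma$.

The new cocycle still has an analytic invariant line, with large Chern numbers,
so that the operation can be repeated. The final passage to the limit is in the
spirit of Anosov and Katok \cite{AK}, but the frequencies stay fixed and
Diophantine.

\subsection{Outline}

Section~\ref{Sec_set} gives the notations and the arithmetic hypotheses. In
Section~\ref{Sec_sol} we build the lattice of solitons over the model $E$. We
use the description of solitons by residue conditions, and the reversal of these
conditions by Blaschke factors. Both are classical in inverse scattering (see
\cite{DKKZ,KMM,BJM}). In Section~\ref{Sec_gen} we transfer the construction to
more general cocycles, with an arbitrarily small loss in the domain of
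analyticity. Theorems~\ref{Th_deg} and \ref{Th_pump} are proved in
Section~\ref{Sec_lim}. Section~\ref{Sec_app} contains the proof of
Eq.~\eqref{quant}, a factorization lemma, and the proof that the arithmetic
hypotheses hold almost everywhere.

\section{Functional setting}
\label{Sec_set}

From now on $a=(\alpha,\beta)$, with $1,\alpha,\beta$ rationally independent.
For real $x$, $\|x\|$ is the distance to $\Z$. The open disc of radius $\rho$
centered at $0\in\R^2$ is $\DD_\rho$, and $\cT(\Omega)=\R^2+i\Omega$ is the tube
over $\Omega\subset\R^2$. For a scalar or matrix function $f$, $f^*(z)$ is the
adjoint of $f(\bar z)$. A holomorphic map into $SL(2,\C)$ is called
\emph{unitary} if it takes values in $SU(2)$ at real points.

We shall change the Poincar\'e section many times. The following notation, a
version of the commuting cocycles used in renormalization \cite{Kr}, makes this
easy.

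\begin{notation}
\label{Not_sys}
For $m\in\Z^3$, set $\widehat m=(m_1+\alpha m_3,m_2+\beta m_3)$. A
\emph{system} is a family $\cA=(\cA_m)_{m\in\Z^3}$ of maps from a tube to
$SL(2,\C)$ such that
\[
\cA_{m+m'}(\theta)=\cA_m(\theta+\widehat{m'})\cA_{m'}(\theta).
\]
Its conjugate by a map $B$, not necessarily periodic, is
\[
(B\cdot\cA)_m(\theta)=B(\theta+\widehat m)\cA_m(\theta)B(\theta)^{-1}.
\]
A cocycle $A$ is identified with the system $\cA_m=A^{(m_3)}$.
\end{notation}

Cocycles are exactly the systems which equal $I$ on $\Z^2\times\{0\}$. A
conjugacy between two cocycles is thus automatically $\Z^2$-periodic.

Let $(f_1,f_2,f_3)$ be a positively oriented basis of $\Z^3$. By rational
independence, $(\widehat f_1,\widehat f_2)$ is a basis of $\R^2$, and we may
write
\begin{equation}
\label{basis}
\widehat f_3=\alpha'\widehat f_1+\beta'\widehat f_2,\qquad
\theta=\theta_0+x\widehat f_1+s\widehat f_2,
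\end{equation}
with any real origin $\theta_0$. A cocycle in the variables $(x,s)$ over the
rotation by $(\alpha',\beta')$ also defines a system, equal to $I$ on $f_1$ and
$f_2$.

An \emph{invariant projection} of an $SU(2)$-valued system is a smooth field $Q$
of orthogonal projections of rank one on $\R^2$, such that
$\cA_mQ\cA_m^{-1}=Q(\cdot+\widehat m)$. Choose a smooth unit section $u$ of its
range over $\R^2$, and write $\cA_mu=e(\phi_m)u(\cdot+\widehat m)$ with $\phi_m$
smooth and real. The relation defining a system shows that
\[
\Phi(m,m'):=\phi_m(\theta+\widehat{m'})-\phi_m(\theta)
-\phi_{m'}(\theta+\widehat m)+\phi_{m'}(\theta)
\]
is an integer, independent of $\theta$, and bilinear alternating in $(m,m')$. It
does not depend on $u$. Hence
\[
\Phi(m,m')=\det(c,m,m')
\]
for a unique $c\in\Z^3$, which we call the \emph{class} of $Q$. It is preserved
by unitary conjugacies and can be computed in any positively oriented basis.
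This is the usual description of a Chern class by factors of automorphy
\cite[\S2]{Mu}. In particular, $\Phi(f_1,f_2)$ is up to sign the Chern number of
the line bundle induced on $\R^2/(\Z\widehat f_1+\Z\widehat f_2)$.

\begin{lemma}
\label{Lm_class}
If a smooth cocycle $A$ has an invariant projection $Q$ of class $c$, then
\[
P:=\frac1{2\pi i}\int_{\T^2}\tr(QA^{-1}\nabla A)
=(c_2+\beta c_3,\,-c_1-\alpha c_3),
\]
and $\deg_vA=|P\cdot v|=|\det(v,\widehat c)|$.
\end{lemma}

(The proof is in Appendix~\ref{Sec_class}.)

We turn to the frequencies. A small absolute constant $\gamma\in(0,1)$ is fixed
in Appendix~\ref{Sec_arith}. A large absolute constant $R\geq4$ is then fixed in
Section~\ref{Sec_sol}. We set
\[
h=\frac1{16R},\qquad\sigma_0=\frac1{4R^2}.
\]

\begin{notation}
\label{Not_adm}
Let $N\geq1$, and let $p,n$ be integers prime to $N$. Set
\[
\sigma=N\beta-n,\quad\delta=N\alpha-p,\quad y=\frac{R\sigma}N,\quad
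\nu=\frac\delta\sigma,\quad D=\frac\nu{Ry}.
\]
For $k\in\Z$, define $j_k$ modulo $N$ by $j_kn\equiv-k$. The triple $(N,p,n)$ is
\emph{admissible} if $0<\sigma<\sigma_0$, $0<D<1$, and
\begin{equation}
\label{sep}
X_k:=\frac1{Ry}\left\|\frac{pj_k+\nu k}N\right\|
\geq\frac\gamma{(1+|k|/N)^2},\qquad\forall k\neq0.
\end{equation}
\end{notation}

For an admissible triple, we have
\begin{equation}
\label{small}
0<\nu<Ry<\frac1{4N}.
\end{equation}

\begin{hypo}[Diophantine condition]
\label{H1}
There are $c',\tau>0$ such that $\|q\cdot a\|\geq c'|q|^{-\tau}$ for all
$q\in\Z^2\setminus\{0\}$.
\end{hypo}

\begin{hypo}[Admissible approximations]
\label{H2}
For all $\sigma_*\in(0,\sigma_0)$, there is a sequence of admissible triples
along which $N\to\infty$ and $\sigma\to\sigma_*$.
\end{hypo}

The set $\cG$ consists of the $(\alpha,\beta)$ such that, for every positively
oriented basis of $\Z^3$, the pair $(\alpha',\beta')$ of Eq.~\eqref{basis}
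satisfies both hypotheses. It has full measure by Lemma~\ref{Lm_arith}.

\begin{rem}
Hypothesis~\ref{H1} is only used to solve
$\chi\circ T-\chi=\psi-\int_{\T^2}\psi$ by Fourier series. If $\psi$ is periodic
and holomorphic on an open convex tube, the solution with zero mean is
holomorphic on the same tube. It depends continuously on $\psi$ for locally
uniform convergence, and it is real if $\psi$ is.
\end{rem}

\section{A lattice of solitons over the model cocycle}
\label{Sec_sol}

In this section $\theta=(x,s)$. The cocycle $E(x)$ has the invariant projection
$\diag(1,0)$, of class $(0,-1,0)$. We prove that it can be perturbed as follows.

\begin{proposition}
\label{Pr_model}
Consider a sequence of admissible triples with $N\to\infty$. For large $N$,
there is a unitary cocycle $E_N$ on $\C\times\{|\im s|<h/2\}$ such that:
\begin{itemize}
\item[(i)] $E_N\to E$ locally uniformly;
\item[(ii)] $E_N$ has an invariant projection $Q_N$ of primitive class
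$c_N=(-p,-1-n,N)$, so that $\widehat c_N=(\delta,\sigma-1)$;
\item[(iii)] $Q_N$ extends holomorphically to the tube over a neighborhood of
the segment $\{t\widehat c_N;\ |t|\leq h/2\}$.
\end{itemize}
\end{proposition}

In this section, $C$ denotes absolute constants. They do not depend on $R$, on
the triple, or on the integer $K$ below.

\subsection{Poles and norming constants}

For $k\in\Z$, define the following functions of $s$:
\begin{gather*}
w_k=s+\frac kN,\qquad
\xi_k=\frac{pj_k}N+\nu w_k+\frac\delta{2N}\pmod1,\\
z_k=\xi_k+iy,\qquad z_k^*=\xi_k-iy,\\
\Gamma_k=e\left(2iRw_k+R^2Dw_k^2+\frac{pj_k(j_k-1)}N\right).
\end{gather*}
They do not depend on the representative of $j_k$, and they are unchanged under
$(k,s)\mapsto(k-N,s+1)$. Under $(k,s)\mapsto(k-n,s+\beta)$, $j_k$ increases by
$1$ and $w_k$ by $\sigma/N$. Since $\nu=R^2D\sigma/N$, this gives
\begin{equation}
\label{cov}
\xi_{k-n}(s+\beta)=\xi_k(s)+\alpha,\qquad
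\Gamma_{k-n}(s+\beta)=e(2z_k(s))\,\Gamma_k(s).
\end{equation}
The differences $\xi_k-\xi_m$ are real and independent of $s$, and
$\|\xi_k-\xi_m\|=RyX_{k-m}$. In particular the poles $z_k$ are distinct modulo
$1$. We also set
\[
b_k(x)=\frac{\sin\pi(x-z_k)}{\sin\pi(x-z_k^*)},\qquad
\mu=\frac{\sinh2\pi y}\pi,\qquad\kappa(x)=\pi\cot\pi x.
\]
Then $b_k^*=1/b_k$, $b_k'(z_k)=1/(i\mu)$ and $b_k(i\infty)=\exp(-2\pi y)$. For
real $s$, $b_k$ is unimodular on $\R/\Z$, with winding number $1$.

Fix $K\in\Z$, and let $s$ belong to the complex disc
$\Delta_K=\{|s+K/N|<h\}$. We define signs and norming constants by
\begin{equation}
\label{lambda}
\begin{aligned}
\epsilon_k&=1,&\lambda_k&=\Gamma_k\prod_{K<m<k}b_m(z_k)^{-2}
&&\textrm{if }k>K,\\
\epsilon_k&=-1,&\lambda_k&=\Gamma_k^{-1}\prod_{k<m\leq K}b_m(z_k)^{-2}
&&\textrm{if }k\leq K.
\end{aligned}
\end{equation}
The indices are grouped in layers $I_\ell=\{k;\ \ell N<k-K\leq(\ell+1)N\}$,
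$\ell\in\Z$. The solitons interact through the matrices
\[
\cK^\pm_{km}=i\mu\,\kappa\big(\xi_k-\xi_m\pm i(\epsilon_k+\epsilon_m)y\big)
\quad(k\neq m),\qquad\cK^\pm_{kk}=0.
\]

Both $\lambda_k$ and $\cK^\pm$ contain small divisors, since two poles can be
arbitrarily close. By Eq.~\eqref{sep}, this only happens for distant layers,
where the decay of $\Gamma_k^{\epsilon_k}$ prevails.

\begin{lemma}
\label{Lm_est}
If $R$ is large enough, then for all $s\in\Delta_K$:
\begin{itemize}
\item[(i)] $|\lambda_k|+|\lambda_k^*|\leq C\exp(-2|k-K|/N)$ and
$\re(\lambda_k\lambda_k^*)\geq0$;
\item[(ii)] the block of $\cK^\pm$ from $l^2(I_{\ell'})$ to $l^2(I_\ell)$ has
norm at most $C(1+|\ell-\ell'|)^2/R$.
\end{itemize}
\end{lemma}

\begin{proof}
We estimate in turn the Blaschke products, the factors $\Gamma_k$ and the
kernels.

\step{First step: the Blaschke products}
Since $R\geq4$ and $y\leq1/16$,
\[
|b_m(z_k)|^{-2}=1+\frac{\sinh^22\pi y}{\sin^2\pi(\xi_k-\xi_m)}
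\leq1+X_{k-m}^{-2}.
\]
For an integer $W\geq1$, let $J(t)$ be the number of $k\in\{1,\dots,WN\}$ such
that $X_k\leq t$. When $k$ runs over $N$ consecutive integers, $pj_k$ takes each
value modulo $N$ once. By Eq.~\eqref{small}, the points $(pj_k+\nu k)/N$ are
then $3/(4N)$-separated modulo $1$. Hence $J(t)\leq W(1+t)$.

Now let $t<\gamma/8$. If $k\neq k'$ and $X_k,X_{k'}\leq t$, then
$X_{k-k'}\leq2t$, and Eq.~\eqref{sep} yields
$|k-k'|\geq\frac N2\sqrt{\gamma/(2t)}$. This also applies to $k'=0$, for which
$X_0=0$. Thus $J(t)\leq CW\sqrt t$ in this range. Altogether,
\[
\sum_{k=1}^{WN}\log(1+X_k^{-2})=\int_0^\infty\frac{2J(t)}{t(1+t^2)}\,dt\leq CW.
\]
As $X_{-k}=X_k$, the products in Eq.~\eqref{lambda} have modulus at most
$\exp(C+C|k-K|/N)$. They are independent of $s$.

\step{Second step: the factors $\Gamma_k$}
Write $w_k=w+\zeta$, with $w=(k-K)/N$ and $|\zeta|<h$. Then
\[
\epsilon_k\log|\Gamma_k|
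\leq-4\pi R(|w|-h)+2\pi R^2(2|w|h+h^2)\leq-3\pi R|w|+1,
\]
and likewise for $\Gamma_k^*$. This gives the bound in (i) for large $R$.
Moreover $\lambda_k\lambda_k^*$ is a positive multiple of
$\exp(-8\pi\epsilon_kRw_k)$, whose argument is at most $8\pi Rh=\pi/2$ in
absolute value.

\step{Third step: the kernels}
Let $r_0$ be an integer nearest to $N\nu(\ell-\ell')$. For $k\in I_\ell$ and
$m\in I_{\ell'}$, the argument of $\kappa$ in $\cK^\pm_{km}$ equals
$(r+\zeta)/N$ modulo $1$, where
\[
r\equiv pj_k-pj_m+r_0\pmod N,\qquad|r|\leq\frac N2,\qquad
|\zeta|\leq\frac12+\frac14+\frac18.
\]
Each residue $r$ occurs once in each row and each column of the block.

If $r\neq0$, then $\kappa((r+\zeta)/N)=\kappa(r/N)+O(N/r^2)$. The error terms
form a matrix of norm $O(N)$ by Schur's test. Up to permutations, the main terms
form a circulant matrix. Its norm is at most $\pi N$, because
\[
\sum_{r=1}^{N-1}\cot(\pi r/N)\,e(rl/N)=i(N-2l)\qquad(0<l<N),
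\]
and the sum vanishes for $l=0$. The entries with $r\neq0$ thus contribute at
most $C\mu N\leq C/R$ to the norm. Finally, by Eq.~\eqref{sep}, an entry with
$r=0$ and $k\neq m$ is bounded by
\[
\frac{Cy}{\|\xi_k-\xi_m\|}=\frac C{RX_{k-m}}
\leq\frac CR(1+|\ell-\ell'|)^2.\qedhere
\]
\end{proof}

\subsection{The residue problem}

Let $\Lambda\subset\Z$ be a finite interval. We look for row vectors $(f,g)$ of
$1$-periodic meromorphic functions of $x$, bounded as $|\im x|\to\infty$, such
that for $k\in\Lambda$
\begin{equation}
\label{res}
\begin{aligned}
\Res_{z_k}f&=i\mu\lambda_k\,g(z_k),&
\Res_{z_k^*}g&=i\mu\lambda_k^*\,f(z_k^*)&&\textrm{if }k>K,\\
\Res_{z_k}g&=i\mu\lambda_k\,f(z_k),&
\Res_{z_k^*}f&=i\mu\lambda_k^*\,g(z_k^*)&&\textrm{if }k\leq K.
\end{aligned}
\end{equation}
Each function may only have simple poles, at the points where its residue is
listed. For real $s$, the condition at $z_k^*$ for $(f,g)$ is the condition at
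$z_k$ for $(-g^*,f^*)$.

\begin{lemma}
\label{Lm_solve}
If $R$ is large enough, then for $s\in\Delta_K$ the solutions to
Eq.~\eqref{res} form a space of dimension $2$. It is spanned by the rows of a
matrix $M_K^\Lambda(x,s)$, holomorphic off the poles, such that:
\begin{itemize}
\item[(i)] $\|M_K^\Lambda-I\|\leq C/R$ for $|\im x|\geq1$, and
$\det M_K^\Lambda$ is independent of $x$;
\item[(ii)] for real $(x,s)$, $M_K^\Lambda$ is a positive multiple of an element
of $SU(2)$;
\item[(iii)] as $\Lambda\uparrow\Z$, $M_K^\Lambda$ converges to a limit $M_K$,
uniformly on the sets where $\im x-\nu\im s$ stays away from $\pm y$.
\end{itemize}
\end{lemma}

\begin{proof}
By Liouville's theorem, a pair with the allowed poles has the form
\[
f=f_0+i\mu\sum_{k\in\Lambda}F_k\,\kappa(x-\xi_k-i\epsilon_ky),\qquad
g=g_0+i\mu\sum_{k\in\Lambda}G_k\,\kappa(x-\xi_k+i\epsilon_ky).
\]
For $k\in\Lambda$, let $a_k=\lambda_k$ if $k>K$ and $a_k=\lambda_k^*$ if
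$k\leq K$. Let $a_k=0$ outside $\Lambda$. Since
$i\mu\kappa(2iy)=\cosh2\pi y=:\chi$, Eq.~\eqref{res} becomes
\begin{equation}
\label{lin}
\begin{pmatrix}1&-\epsilon_k\chi a_k\\ \epsilon_k\chi a_k^*&1\end{pmatrix}
\begin{pmatrix}F_k\\G_k\end{pmatrix}
=\begin{pmatrix}a_k\big(g_0+(\cK^+G)_k\big)\\
a_k^*\big(f_0+(\cK^-F)_k\big)\end{pmatrix}.
\end{equation}
By Lemma~\ref{Lm_est}(i), the matrix on the left has bounded entries and a
determinant of modulus at least $1$. Its inverse is therefore bounded by $C$.

We solve Eq.~\eqref{lin} in the norm
$\sup_\ell\exp(|\ell|)\|(F,G)\|_{l^2(I_\ell)}$. By Lemma~\ref{Lm_est}, the
operator on the right has norm at most
\[
\frac CR\sup_\ell\ \exp(-|\ell|)\sum_{\ell'}(1+|\ell-\ell'|)^2\exp(-|\ell'|)
\leq\frac CR.
\]
The source term has norm at most $C\sqrt N(|f_0|+|g_0|)$. For large $R$, the
Neumann series gives a unique solution for each $(f_0,g_0)$, holomorphic in $s$.
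The Cauchy--Schwarz inequality in each layer yields
\[
\mu\sum_k(|F_k|+|G_k|)\leq C\mu N(|f_0|+|g_0|)\leq\frac CR(|f_0|+|g_0|).
\]

We take $(f_0,g_0)=(1,0)$ and $(0,1)$ for the two rows of $M_K^\Lambda$. The
bound in (i) follows. By Eq.~\eqref{res}, the determinant has no residue at any
pole, so it is constant. For real $s$, uniqueness shows that the second row is
$(-g^*,f^*)$ if the first one is $(f,g)$. This gives (ii). Finally, $a_k$ decays
like $\exp(-2|\ell|)$ while the weight is only $\exp(|\ell|)$. Hence the
operators and the source in Eq.~\eqref{lin} converge in norm as
$\Lambda\uparrow\Z$, uniformly in $s$. So $(F,G)$ converges in $l^1$, which
proves (iii).
\end{proof}

We now fix $R$, large enough for both lemmas and such that the bound in
Lemma~\ref{Lm_solve}(i) is at most $1/100$. Let $(u_1,u_2)$ be the first column
of $M_K(i\infty,s)/\sqrt{\det M_K}$. With principal square roots, set
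\[
\zeta_K=\sqrt{u_1u_1^*+u_2u_2^*},\qquad
Z_K=\frac1{\zeta_K}\begin{pmatrix}u_1^*&u_2^*\\-u_2&u_1\end{pmatrix}
\frac{M_K}{\sqrt{\det M_K}}.
\]
Then $Z_K$ is unitary, and $\|Z_K^{\pm1}\|\leq C$ for $|\im x|\geq1$. The first
column of $Z_K(i\infty,s)$ is $(\zeta_K(s),0)$, with $\zeta_K>0$ for real $s$.
We define $Z_K^\Lambda$ from $M_K^\Lambda$ in the same way.

\subsection{Proof of Proposition~\ref{Pr_model}}

\step{First step: dependence on $K$}
We claim that, wherever both sides are defined,
\begin{equation}
\label{flip}
Z_{K-N}(x,s+1)=Z_K(x,s),\qquad Z_{K-1}=Z_K\diag(b_K^{-1},b_K).
\end{equation}
The first identity is a relabelling. By analytic continuation and
Lemma~\ref{Lm_solve}(iii), it suffices to prove the second one for real $s$ and
finite $\Lambda\ni K$.

Let $(f,g)$ solve Eq.~\eqref{res}, and set
$(\tilde f,\tilde g)=(f/b_K,gb_K)$. At $z_k$, the new pair satisfies the same
condition, with $\lambda_k$ multiplied by $b_K(z_k)^{-2}$ if $k>K$, and by
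$b_K(z_k)^2$ if $k<K$. At $z_K$, the function $\tilde g$ is regular, and
\[
\Res_{z_K}\tilde f=i\mu f(z_K),\qquad\tilde g(z_K)=\Gamma_K^{-1}f(z_K).
\]
These are the conditions \eqref{lambda}--\eqref{res} for $K-1$. The conditions
at the points $z_k^*$ follow, since the transformation commutes with
$(f,g)\mapsto(-g^*,f^*)$.

Hence $Z^\Lambda_K\diag(b_K^{-1},b_K)=LZ^\Lambda_{K-1}$, with $L$ independent of
$x$. Taking $x$ real shows that $L\in SU(2)$. Taking $x=i\infty$ shows that the
first column of $L$ is a positive multiple of $(1,0)$. Thus $L=I$.

\step{Second step: definition of the cocycle}
For large $N$, the discs $|s+K/N|<3h/4$ cover the strip $|\im s|<h/2$, and on
such a disc $s+\beta\in\Delta_{K-n}$. There we set
\begin{equation}
\label{EN}
\begin{aligned}
E_N(x,s)&=Z_{K-n}(x+\alpha,s+\beta)\,E(x)\,Z_K(x,s)^{-1},\\
Q_N(x,s)&=Z_K(x,s)\diag(1,0)Z_K(x,s)^{-1}.
\end{aligned}
\end{equation}
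By Eq.~\eqref{cov}, we have $b_{K-n}\circ T=b_K$. Eq.~\eqref{flip} then shows
that both expressions are independent of $K$ and $\Z^2$-periodic. At real
points, $E_N\in SU(2)$ and $Q_N$ is an invariant projection. Moreover $Q_N$ is
holomorphic for
\[
|\im x-\nu\im s|<y,\qquad|\im s|<h/2.
\]
If $\im\theta=t(\delta,\sigma-1)$ with $|t|\leq h/2$, then
$|\im x-\nu\im s|=|t|\nu<y$ and $|\im s|<h/2$. This will give item (iii).

We next remove the singularities of $E_N$. Let $s$ be real. By Eq.~\eqref{cov},
the rows of
\[
Z_{K-n}^{\Lambda-n}(x+\alpha,s+\beta)E(x)
\]
have the same allowed poles and satisfy the same conditions \eqref{res} as the
rows of $Z_K^\Lambda(x,s)$. Near $z_k$ with $k>K$, each of these two matrices is
therefore a holomorphic matrix of determinant $1$, multiplied on the right by
\[
\begin{pmatrix}1&0\\i\mu\lambda_k/(x-z_k)&1\end{pmatrix}.
\]
The same holds at the other poles, with the corresponding triangular factor.
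These factors cancel in the quotient, which is thus entire in $x$. It is
periodic and $O(\exp(2\pi|\im x|))$, hence it is a linear combination of
$e(-x)$, $1$ and $e(x)$. Letting $\Lambda\uparrow\Z$, the same is true of
$E_N(\cdot,s)$.

The three coefficients can be read from Eq.~\eqref{EN} on the line $\im x=1$.
They therefore extend holomorphically to $|\im s|<h/2$, where they are bounded
by $C$. So $E_N$ is a unitary cocycle on $\C\times\{|\im s|<h/2\}$, locally
bounded uniformly in $N$.

\step{Third step: a trace formula}
We use the following observation twice. Suppose that continuous functions
$\psi_K$ on $\Delta_K\cap\R$ satisfy $\psi_{K-1}=\psi_K+\tau$ and
$\psi_{K-N}(s+1)=\psi_K(s)$, for some constant $\tau$. Then
$\psi=\psi_K+\tau(K+Ns)$ is independent of $K$ and $1$-periodic, and
\begin{equation}
\label{mean}
\psi_{K-n}(s+\beta)-\psi_K(s)=\psi(s+\beta)-\psi(s)-\tau\sigma.
\end{equation}
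The left-hand side thus has mean $-\tau\sigma$ over $s\in\T$.

Letting $x\to i\infty$ in Eq.~\eqref{EN}, we find that the coefficient of
$e(-x)$ in the upper left entry of $E_N$ is
\[
t(s)=\zeta_{K-n}(s+\beta)/\zeta_K(s)>0,\qquad s\in\R.
\]
By Eq.~\eqref{flip}, we may apply Eq.~\eqref{mean} to $\log\zeta_K$ with
$\tau=2\pi y$. This gives $\int_\T\log t=-2\pi y\sigma$. For $U,V\in SU(2)$ we
have $\|U-V\|^2=2-\tr(V^{-1}U)$. Therefore
\[
\int_{\T^2}\|E_N-E\|^2=2\int_\T(1-t)\leq-2\int_\T\log t=4\pi y\sigma.
\]
The right-hand side tends to zero as $N\to\infty$. Together with the uniform
bound of the second step and Montel's theorem, this proves item (i).

\step{Fourth step: the class}
At real points, let $u_K$ be the first column of $Z_K$, and set
\[
\psi_K(s)=\frac1{2\pi i}\int_0^1\langle u_K,\partial_xu_K\rangle\,dx,
\]
the scalar product being linear in its second argument. Since
$u_{K-1}=u_K/b_K$, Eq.~\eqref{mean} applies with $\tau=-1$. Differentiating
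$E_Nu_K=e(-x)\,u_{K-n}\circ T$ gives
\[
\frac1{2\pi i}\int_0^1\tr(Q_NE_N^{-1}\partial_xE_N)\,dx
=-1+\psi_{K-n}(s+\beta)-\psi_K(s).
\]
Let $c$ be the class of $Q_N$. Averaging in $s$ and using Lemma~\ref{Lm_class},
we obtain
\[
c_2+\beta c_3=-1+\sigma=-1-n+N\beta.
\]
Hence $c_3=N$ and $c_2=-1-n$. The second component in Lemma~\ref{Lm_class} gives
$2\pi|c_1+p+\delta|\leq\sup_{\T^2}\|\partial_sE_N\|$, which tends to zero by
item (i). Since $\delta\to0$, we have $c_1=-p$ for large $N$. This class is
primitive because $p$ is prime to $N$. Items (ii) and (iii) follow.
\qed

\section{Lowering the degree of a split cocycle}
\label{Sec_gen}

We say that a cocycle $A$ is \emph{$\rho$-split with class $c$} if it is unitary
on $\cT(\DD_\rho)$, and has an invariant projection of primitive class $c$ which
extends holomorphically to the tube over a neighborhood of the segment
$\DD_\rho\cap\R\widehat c$. This neighborhood may be very thin. Its width plays
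no r\^ole in the next statement, and this is what allows an iteration in a fixed
domain.

\begin{proposition}
\label{Pr_step}
Let $(\alpha,\beta)\in\cG$, and let $A$ be $\rho$-split with class $c$, where
$\rho\leq h|\widehat c|/4$. Let $0<\rho'<\rho$ and $0<\sigma_*<\sigma_0$. Then
there is a sequence of $\rho'$-split cocycles $A_N$, with classes $c_N$, such
that
\[
A_N\to A\ \textrm{ uniformly on }\cT(\DD_{\rho'}),\qquad
\widehat c_N\to(1-\sigma_*)\widehat c.
\]
\end{proposition}

\begin{proof}
Complete $f_2=-c$ into a positively oriented basis $(f_1,f_2,f_3)$ of $\Z^3$,
and use the coordinates $(x,s)$ of Eq.~\eqref{basis}. Denote by
$(\eta_x,\eta_s)$ the corresponding coordinates of $\eta=\im\theta$. For small
$\eps>0$, consider the compact convex sets
\begin{equation}
\label{sets}
\Omega_0=\overline{\DD}_{\rho'}\cap\{|\eta_x|\leq2\eps\},\qquad
\Omega_+=\overline{\DD}_{\rho'}\cap\{\eta_x\geq\eps\},\qquad
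\Omega_1=\Omega_0\cap\Omega_+.
\end{equation}
``Near $\Omega$'' will mean on the tube over a convex open neighborhood of
$\Omega$, independent of $N$, and symmetric if $\Omega$ is. We choose $\eps$ so
small that $\Omega_1$ has non-empty interior, the projection $Q$ is holomorphic
near $\Omega_0$, and $|\eta_s|<h/2$ on $\Omega_0$.

\step{First step: reduction to the model near $\Omega_0$}
The range of $Q$, with the action of $\cA_{f_1}$ and $\cA_{f_2}$, defines a
holomorphic line bundle on the quotient of the tube by
$\Z\widehat f_1+\Z\widehat f_2$. This quotient is a logarithmically convex
Reinhardt domain in $(\C\setminus\{0\})^2$. It is thus a Stein manifold, and it
retracts on the real torus. The Chern number of the bundle is
$\pm\det(c,f_1,f_2)=0$. On a Stein manifold, a holomorphic line bundle with zero
first Chern class is holomorphically trivial \cite[Chapter~VII]{Ho}. Hence the
range of $Q$ has a nowhere vanishing holomorphic section $u=(u_1,u_2)$ with
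$\cA_{f_j}u=u(\cdot+\widehat f_j)$ for $j=1,2$.

The vector $\tilde u=(-u_2^*,u_1^*)$ does not vanish, lies in the kernel of $Q$,
and has the same equivariance. Indeed the last two properties hold at real
points. So $\det(u,\tilde u)$ has no zero, and it is positive at real points.
The map $B=(u,\tilde u)/\sqrt{\det(u,\tilde u)}$ is unitary, and
$B^{-1}\cdot\cA$ is a diagonal cocycle in the variables $(x,s)$. The winding
numbers of its first entry in $x$ and $s$ are
\[
\det(c,f_3,f_1)=-1\qquad\textrm{and}\qquad\det(c,f_3,f_2)=0.
\]
This entry is therefore $e(-x+\psi)$, with $\psi$ holomorphic, periodic and
real. By Hypothesis~\ref{H1} for $(\alpha',\beta')$, a diagonal unitary
conjugacy makes $\psi$ constant. A real change of $\theta_0$ makes it zero. We
may thus assume that
\[
\cA=B\cdot\cE\qquad\textrm{near }\Omega_0,
\]
where $\cE$ is the system defined by $E(x)$ in the basis $(f_j)$.

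\step{Second step: insertion of the solitons}
By Hypothesis~\ref{H2} for $(\alpha',\beta')$, we may apply
Proposition~\ref{Pr_model} along a sequence with $\sigma\to\sigma_*$. Let
$\cE^N$ be the system defined by $E_N$ in the basis $(f_j)$. It has an invariant
projection of primitive class $c_N=-pf_1-(1+n)f_2+Nf_3$, and
\[
\widehat c_N=\delta\widehat f_1+(1-\sigma)\widehat c\longrightarrow
(1-\sigma_*)\widehat c.
\]
We must bring $\cB^N:=B\cdot\cE^N$ back to the form of a cocycle over $T$. For
$m\in\Z^2$, identified with $\Z^2\times\{0\}$, we have
\[
\cB^N_m=B\,\cE_m^{-1}\cE^N_m\,B^{-1}.
\]
This tends to $I$ locally uniformly near $\Omega_0$. On each compact set it is
bounded by $C^{1+|m|}$, with $C$ independent of $N$, because $\cE^N_m$ is an
iterate of $E_N$ of order $O(|m|)$.

Let $\varphi$ be the convolution of the indicator function of $[0,1]^2$ with a
Gaussian of integral $1$. It is entire, real on $\R^2$, has Gaussian decay in
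tubes with bounded base, and satisfies $\sum_{m\in\Z^2}\varphi(\theta+m)=1$.
Then
\[
S_N(\theta):=\sum_{m\in\Z^2}\varphi(\theta+m)\,\cB^N_m(\theta)^{-1}
\]
tends to $I$ locally uniformly, and
$S_N(\theta+m)=\cB^N_m(\theta)S_N(\theta)$ for $m\in\Z^2$. In particular
$\det S_N$ is periodic, and tends to $1$ uniformly near $\Omega_0$. At real
points, $S_N$ belongs to the real vector space $\R\,SU(2)$. After division by
$\sqrt{\det S_N}$, we may therefore assume that $S_N$ is unitary. The system
\[
\widetilde A_N:=(S_N^{-1}B)\cdot\cE^N
\]
is a unitary cocycle over $T$, and $\widetilde A_N\to A$ uniformly near
$\Omega_0$. It remains to extend it from this thin tube to $\cT(\DD_{\rho'})$.

\step{Third step: comparison near $\Omega_1$}
Near $\Omega_1$, $\im x$ is bounded below by a positive constant, so that $E$ is
uniformly hyperbolic. Let $T'$ be the rotation by $(\alpha',\beta')$, and let
$E_{N,ij}$ be the entries of $E_N$. The line spanned by $(1,g)$ is invariant if
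\[
g\circ T'=\frac{E_{N,21}+E_{N,22}\,g}{E_{N,11}+E_{N,12}\,g}.
\]
The right-hand side tends to $e(2x)g$. For large $N$, this is thus a fixed point
equation for a uniform contraction of the unit ball of bounded periodic
holomorphic functions. Its solution $g_N$ tends to zero. The inverse cocycle
gives likewise an invariant line spanned by $(g_N',1)$, with $g_N'\to0$.

In the frame formed by these two vectors, normalized to have determinant $1$,
$E_N$ is diagonal with first entry $e(-x+\psi_N)$, where $\psi_N\to0$. By
Hypothesis~\ref{H1}, a diagonal conjugacy tending to $I$ makes $\psi_N$ a
complex constant. We obtain maps $Y_N\to I$ near $\Omega_1$, and complex
multiples $\tau_N\to0$ of $\widehat f_1$, such that
$Y_N\cdot\cE^N=\cE(\cdot+\tau_N)$. Therefore
\[
G_N:=B(\cdot+\tau_N)\,Y_N\,B^{-1}S_N\qquad\textrm{satisfies}\qquad
G_N\cdot\widetilde A_N=A(\cdot+\tau_N).
\]
As a conjugacy between two cocycles over $T$, $G_N$ is $\Z^2$-periodic. It tends
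to $I$ locally uniformly, hence uniformly near $\Omega_1$.

\step{Fourth step: gluing}
By Lemma~\ref{Lm_Cartan}, we can write $G_N=G_N^+U_N$. Here $G_N^+$ and $U_N$
are periodic and holomorphic over the interiors of $\Omega_+$ and $\Omega_0$
respectively, both tend to $I$ uniformly, and $U_N$ is unitary. Over the
interior of $\Omega_1$ we have
\[
U_N\cdot\widetilde A_N=(G_N^+)^{-1}\cdot A(\cdot+\tau_N).
\]
So the unitary cocycle $A_N:=U_N\cdot\widetilde A_N$ extends holomorphically
over the interior of $\Omega_+$. The identity $A_N=(A_N^*)^{-1}$ extends it over
the interior of $-\Omega_+$. It is then defined on $\cT(\DD_{\rho'})$, where it
converges uniformly to $A$.

Conjugating $Q_N$ by $U_NS_N^{-1}B$ gives an invariant projection of $A_N$, of
class $c_N$. For large $N$, the segment $\DD_{\rho'}\cap\R\widehat c_N$ lies in
the interior of $\Omega_0$, since its direction tends to that of $\widehat c$.
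It also lies in $\{t\widehat c_N;\ |t|\leq h/2\}$, since
$\rho'<h|\widehat c|/4\leq h|\widehat c_N|/2$. By
Proposition~\ref{Pr_model}(iii), $A_N$ is $\rho'$-split.
\end{proof}

\section{Passing to the limit: the main theorems}
\label{Sec_lim}

\subsection{Proof of Theorem~\ref{Th_deg}}

Choose radii $hd/4=\rho_0>\rho_1>\dots>hd/8$. We work in the complete metric
space of bounded unitary cocycles on $\cT(\DD_{hd/8})$, with the uniform
distance. We construct $\rho_i$-split cocycles $A_i$ with $d_i:=\deg_vA_i>d$,
and nested closed balls $\mathbb B_i$ centered at $A_i$, of positive radius at
most $2^{-i}\eps$.

We start from $A_0(\theta)=E(q\cdot\theta)$. It has the constant invariant
projection $\diag(1,0)$, of primitive class $(q_2,-q_1,0)$, and
$d_0=|q\cdot v|>d$.

Suppose that $A_i$ is constructed, with class $c^{(i)}$, and lies in the
interior of $\mathbb B_{i-1}$ if $i\geq1$. By upper semicontinuity, we can
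choose $\mathbb B_i$, contained in the previous ball, such that
\begin{equation}
\label{ball}
\deg_v\leq d_i+2^{-i}\qquad\textrm{on }\mathbb B_i.
\end{equation}
Lemma~\ref{Lm_class} gives $|\widehat{c^{(i)}}|\geq d_i>d$, so that
$\rho_i\leq h|\widehat{c^{(i)}}|/4$. We apply Proposition~\ref{Pr_step} with
$\rho'=\rho_{i+1}$ and
\[
\sigma_*=\min\left(\frac{\sigma_0}2,\frac{d_i-d}{2d_i}\right).
\]
By Lemma~\ref{Lm_class}, the degrees of the resulting cocycles tend to
$(1-\sigma_*)d_i>d$. We take for $A_{i+1}$ one of them which lies in the
interior of $\mathbb B_i$ and satisfies
\[
d<d_{i+1}\leq(1-\sigma_*/2)\,d_i.
\]

Since $d_i-d_{i+1}\geq\frac14\min(\sigma_0d,d_i-d)$, the sequence $d_i$
decreases to $d$. The cocycles $A_i$ converge to some $A$ which belongs to all
the balls. Eq.~\eqref{ball} gives $\deg_vA\leq d$. Upper semicontinuity at $A$
gives $\deg_vA\geq\lim d_i=d$. Finally, $A\in\mathbb B_0$ is the required
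estimate.
\qed

\subsection{Proof of Theorem~\ref{Th_pump}}

Almost every $\omega$ has the form $\omega_3(\alpha,\beta,1)$ with
$\omega_3\neq0$ and $(\alpha,\beta)\in\cG$. The case $\cP=0$ is given by $H=0$.
Otherwise, Theorem~\ref{Th_deg} yields an analytic cocycle $A$ such that
\[
2\pi|\omega_1\omega_3|\deg_{(1,0)}A=\cP.
\]
We first construct a real analytic map $W:\T^2\times\R\to SU(2)$ such that
\begin{equation}
\label{susp}
W(\theta,t+1)=W(\theta+a,t)A(\theta).
\end{equation}
Since $SU(2)$ is a $3$-sphere, $A$ is homotopic to $I$. Take a smooth homotopy
$W_0$, equal to $I$ near $t=0$ and to $A$ near $t=1$, and extend it by
Eq.~\eqref{susp}. Let $\chi$ be smooth and compactly supported, with
$\sum_j\chi(t-j)=1$. For $F=\chi(t)W_0$ we have
\[
W_0(\theta,t)=\sum_{j\in\Z}F(\theta+ja,t-j)A^{(j)}(\theta).
\]
In this series, replace $F$ by its convolution in $(\theta,t)$ with a Gaussian
of small variance. The sum still satisfies Eq.~\eqref{susp}. It is analytic,
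since $A^{(j)}$ grows at most exponentially in $|j|$ on a small tube. At real
points it belongs to $\R\,SU(2)$ and is uniformly close to $W_0$. Dividing it by
the square root of its determinant gives $W$.

By Eq.~\eqref{susp}, the formula
\[
H(\theta+ta,t)=i\omega_3\,\partial_tW(\theta,t)\,W(\theta,t)^{-1}
\]
defines a real analytic traceless Hermitian function on $\T^3$. For $n\in\Z$ and
$0\leq t<1$, its propagator is
\[
U\big(n/\omega_3,(\theta+ta,t)\big)
=W(\theta+na,t)\,A^{(n)}(\theta)\,W(\theta,t)^{-1}.
\]
Hence
$\|\partial_1U(n/\omega_3,\cdot)\|_{L^2}=\|\partial_1A^{(|n|)}\|_{L^2}+O(1)$,
and $\cP_1(H)=\cP$.
\qed

\section{Appendix}
\label{Sec_app}

\subsection{The degree in the presence of a smooth invariant line}
\label{Sec_class}

\begin{proof}[Proof of Lemma~\ref{Lm_class}]
With $u$ and $\phi_m$ as in Section~\ref{Sec_set}, define real $1$-forms on
$\R^2$ by
\[
\mathfrak a=\frac1{2\pi i}\langle u,\dd u\rangle,\qquad
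\mathfrak b_m=\frac1{2\pi i}\tr(Q\cA_m^{-1}\dd\cA_m).
\]
Differentiating $\cA_mu=e(\phi_m)u(\cdot+\widehat m)$ gives
\[
\mathfrak b_m=\dd\phi_m+\mathfrak a(\cdot+\widehat m)-\mathfrak a.
\]
The forms $\mathfrak b_m$ are $\Z^2$-periodic, and we denote their means by
$P_m$. They vanish for $m\in\Z^2\times\{0\}$, so that $\dd\mathfrak a$ is
periodic too. Let $\Theta\,\dd\theta_1\wedge\dd\theta_2$ be its mean. By Stokes'
formula,
\[
\int_\theta^{\theta+\widehat{m'}}\mathfrak b_m
-\int_\theta^{\theta+\widehat m}\mathfrak b_{m'}
=\Phi(m,m')+\int\dd\mathfrak a,
\]
where the last integral is over the oriented parallelogram spanned by
$(\widehat m,\widehat{m'})$ at $\theta$. Averaging over $\theta$, we get
\[
P_m(\widehat{m'})-P_{m'}(\widehat m)
=\det(c,m,m')+\Theta\det(\widehat m,\widehat{m'}).
\]
Let $(e_j)$ be the canonical basis. The pair $(e_1,e_2)$ gives $\Theta=-c_3$.
The pairs $(e_3,e_1)$ and $(e_3,e_2)$ then give the two components of
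$P=P_{e_3}$.

Now set $X_n=(A^{(n)})^{-1}\partial_vA^{(n)}$. By invariance,
\[
[X_n,Q]=(A^{(n)})^{-1}(\partial_vQ\circ T^n)A^{(n)}-\partial_vQ,
\]
which is bounded. So the off-diagonal entries of $X_n$ relative to $Q$ are
bounded. Its diagonal entries are
$\pm2\pi i\sum_{j=0}^{n-1}\mathfrak b_{e_3}(v)\circ T^j$. By unique ergodicity,
$\|X_n\|/(2\pi n)$ tends uniformly to $|P\cdot v|$.
\end{proof}

\subsection{A factorization lemma}

The following is a version of Cartan's lemma on holomorphic matrices, in which
one factor is required to be unitary.

\begin{lemma}
\label{Lm_Cartan}
Let $\Omega_0,\Omega_+,\Omega_1$ be given by Eq.~\eqref{sets}. Let $G_N$ be
$\Z^2$-periodic holomorphic maps into $SL(2,\C)$, tending to $I$ uniformly near
$\Omega_1$. For large $N$, we have $G_N=G_N^+U_N$ on $\cT(\Omega_1)$, where
$G_N^+$ and $U_N$ are periodic maps into $SL(2,\C)$, continuous on
$\cT(\Omega_+)$ and $\cT(\Omega_0)$ respectively, and holomorphic in the
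interiors. Both tend to $I$ uniformly, and $U_N$ is unitary.
\end{lemma}

\begin{proof}
For compact $\Omega$, let $\mathcal W(\Omega)$ be the Banach algebra of matrix
Fourier series $f=\sum_{q\in\Z^2}f_qe(q\cdot\theta)$ with norm
\[
\sum_q\|f_q\|\max_{\eta\in\Omega}\exp(-2\pi q\cdot\eta).
\]
By Cauchy's estimates, $\log G_N\to0$ in $\mathcal W(\Omega_1)$.

Set $\Omega_-=\overline{\DD}_{\rho'}\cap\{\eta_x\leq2\eps\}$. Every segment from
$\Omega_+$ to $\Omega_-$ meets $\Omega_1=\Omega_+\cap\Omega_-$. Hence the
maximum of a linear form on $\Omega_1$ equals its maximum on $\Omega_+$ or its
maximum on $\Omega_-$. Sorting the Fourier modes accordingly gives a bounded
linear splitting $f=f_++f_-$ of $f\in\mathcal W(\Omega_1)$, with
$f_\pm\in\mathcal W(\Omega_\pm)$.

Since $f_-^*\in\mathcal W(-\Omega_-)$, and $-\Omega_-$ contains $\Omega_+$ and
$\Omega_0$, we have
\[
f_++f_-^*\in\mathcal W(\Omega_+),\qquad f_--f_-^*\in\mathcal W(\Omega_0).
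\]
The second function is skew-Hermitian at real points, and both are traceless if
$f$ is. On the real Banach space of traceless elements of
$\mathcal W(\Omega_1)$, the map
\[
f\longmapsto\log\big(\exp(f_++f_-^*)\exp(f_--f_-^*)\big)
\]
is $C^1$ near $0$, and its derivative at $0$ is the identity. The inverse
function theorem concludes the proof.
\end{proof}

\subsection{Arithmetic estimates}
\label{Sec_arith}

\begin{lemma}
\label{Lm_arith}
There is an absolute constant $\gamma\in(0,1)$ such that, for any $R\geq4$,
almost every $(\alpha,\beta)$ satisfies Hypotheses~\ref{H1} and \ref{H2}.
Consequently $\cG$ has full measure.
\end{lemma}

\begin{proof}
The changes of basis are countably many, and they act on $(\alpha,\beta)$ by
projective transformations, which preserve null sets. So the last assertion
follows from the first one. Hypothesis~\ref{H1} classically holds almost
everywhere, and we turn to Hypothesis~\ref{H2}.

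\step{First step: the separation condition}
Fix $N$, integers $p,n$ prime to $N$, and $\sigma\in(0,\sigma_0)$. Regard
$D\in(0,1)$ as a parameter, and set $L=1/(R^2\sigma)>4$. If Eq.~\eqref{sep}
fails, then
\[
|rL+Dw|<\gamma(1+|w|)^{-2}
\]
for some $w=k/N\neq0$ and some integer $r\equiv pj_k\pmod N$. For fixed $r$, the
number $w$ ranges over a coset of $\Z$, which is $\Z$ itself if $r=0$. The
inequality forces $|w|\geq\max(1,|r|)$, and confines $D$ to an interval of
length at most $2\gamma/|w|^3$. The excluded values of $D$ thus have measure at
most
\[
C\gamma\sum_{r\in\Z}\frac1{1+r^2},
\]
with $C$ absolute. We fix $\gamma$ so that this is at most $1/2$.

\step{Second step: counting the triples}
Let $J\subset(0,\sigma_0)$ be a compact interval of positive length. Let
$\mathcal S(N,p,n)$ be the set of $(\alpha,\beta)$ for which the triple is
admissible with $\sigma\in J$. We have
\[
\alpha=\frac pN+\frac{R^2\sigma^2D}{N^2},\qquad\beta=\frac{n+\sigma}N.
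\]
By the first step, $\mathcal S(N,p,n)$ has measure at least $c_JN^{-3}$, where
$c_J>0$ depends only on $J$ and $R$.

For $M\leq N\leq2M$, these sets are pairwise disjoint. Indeed
$0<\alpha-p/N<1/(4M^2)$, while distinct reduced fractions with such denominators
differ by at least $1/(4M^2)$. So $\alpha$ determines $(N,p)$, and $\beta$ then
determines $n$.

Fix a square $\mathcal Q\subset\R^2$, and let $\phi$ be Euler's function. By
M\"obius inversion, the number of pairs $(p,n)$ prime to $N$ with
$\mathcal S(N,p,n)\subset\mathcal Q$ is $(|\mathcal Q|+o(1))\phi(N)^2$. Since
$\phi(N)/N$ has a positive mean, the Cauchy--Schwarz inequality shows that
$\sum_{M\leq N\leq2M}\phi(N)^2N^{-3}$ is bounded below. For large $M$, our sets
therefore cover a proportion at least $c_J'>0$ of $\mathcal Q$, with $c_J'$
independent of $\mathcal Q$.

It follows that the points which belong to infinitely many sets
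$\mathcal S(N,p,n)$ fill a proportion at least $c_J'$ of every square. By
Lebesgue's density theorem, they have full measure. Intersecting over the
intervals $J$ with rational endpoints gives Hypothesis~\ref{H2}.
\end{proof}

\end{document}
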